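# Log-log blow-up for the mass-critical NLS: stability under a log log weight and instability in $L^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The log-log blow-up regime of the mass-critical nonlinear Schrödinger equation is known to be stable in $H^s$ for every $s>0$. We prove that no positive Sobolev regularity is needed: the Fourier weight $(\log\log|\xi|)^\sigma$ suffices. We also settle the endpoint $s=0$ in dimensions $d\ge2$. Every Merle–Raphaël log-log datum is an $L^2$ limit of data whose solutions are global and scatter forward in time.

## 1. Results

Consider
$$iu_t+\Delta u+F(u)=0,\qquad F(u)=|u|^{4/d}u,\qquad x\in\mathbb R^d.\tag{1.1}$$
Let $Q$ be the ground state, and put
$$p=2+\tfrac4d,\quad \nu=\min(1,\tfrac4d),\quad \Lambda=\tfrac d2+y\cdot\nabla,\quad \mathcal E(f)=\int|\nabla f|^2+|f|^2e^{-|y|}.$$

Like the earlier stability results, we assume the Merle–Raphaël *spectral property*: if $f_1\perp Q,\Lambda Q,yQ$ and $f_2\perp\Lambda Q,\Lambda^2Q,\nabla Q$, then $f=f_1+if_2$ satisfies
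$$\int|\nabla f|^2+\tfrac2d\int Q^{\frac4d-1}(y\cdot\nabla Q)\big((1+\tfrac4d)f_1^2+f_2^2\big)\gtrsim\mathcal E(f).$$
It is known for $d\le10$, with numerical assistance for $d\ge2$ [MR1, FMR, YRZ].

Fix a sufficiently small $\alpha^*=\alpha^*(d)>0$. Let $\mathcal L$ be the set of $u_0\in H^1$ with $\|u_0\|_2^2<\|Q\|_2^2+\alpha^*$ whose solution blows up at a finite time $T$ with $\|\nabla u(t)\|_2^2\sim\log|\log(T-t)|/(T-t)$.

**Previous results.** After Perelman's construction [P], Merle and Raphaël [MR1, MR2, R] proved that $\mathcal L$ is open in $H^1$ and contains all negative energy data in this mass range. Stability under $H^s$ perturbations was then proved:

- by Colliander and Raphaël [CR], for $d=2$ and $s>0$;
- by Sun and Zheng [SZ], for $d\ge3$ and $s>1/(1+\nu)$;
- by Ma, Miao, Song and Zheng [MMSZ], for $d\ge3$ and all $s>0$.

Fan and Mendelson [FM] treated certain structured random $L^2$ perturbations for $d=2$. They describe stability in $L^2$ as a long-standing open question and suggest that the answer may be negative.

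**New results.** Define
$$\|f\|_{X^\sigma}=\big\|(\log\log(e^e+|\xi|))^\sigma\hat f\big\|_2 .$$

**Theorem A.** *Let $d\ge1$. There is $\sigma=\sigma(d)$ such that every $u_0\in\mathcal L$ has a neighbourhood in $X^\sigma$ with the following property. For $v_0$ in this neighbourhood, the solution $v$ blows up at a finite time $T$. There are parameters $\lambda(t),x(t),\gamma(t)$ and $v^*\in L^2$ such that, as $t\to T$,*
$$v(t)-\frac{e^{i\gamma(t)}}{\lambda(t)^{d/2}}Q\Big(\frac{\cdot-x(t)}{\lambda(t)}\Big)\to v^*\ \text{ in }L^2,\qquad x(t)\to x(T),\qquad \lambda(t)\sqrt{\frac{\log|\log(T-t)|}{T-t}}\to\sqrt{2\pi}.$$
*Moreover $v^*\notin L^r$ for every $r>2$.*

Every $H^s$ with $s>0$ embeds in $X^\sigma$, as does every logarithmic Sobolev space of positive order. So Theorem A contains the stability theorems of [CR, SZ, MMSZ]. The weight cannot be removed:

**Theorem B.** *Let $d\ge2$, $u_0\in\mathcal L$ and $\epsilon>0$. There is $v_0\in H^1$ with $\|v_0-u_0\|_2<\epsilon$ whose solution exists for all $t\ge0$ and scatters in $L^2$.*

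Scattering data form an open subset of $L^2$, so $\mathcal L$ is nowhere dense in $L^2$. We do not determine the best $\sigma$, and Theorem B leaves $d=1$ open.

**Method.** Both proofs use a forced version of the Merle–Raphaël dynamics (§3). For Theorem A we replace the $I$-method by a continuous version of Bourgain's high–low decomposition [B]. The work done on the collapsing core turns out to be *quadratic* in the high frequencies, so it can be summed over all scales.

For Theorem B we send three small, fast wave packets through the core. Their frequencies and the zero frequency form a rectangle, the resonance exploited in [CKSTT]. The collision pushes the mass of the core below that of $Q$. A degree argument aims the packets.

## 2. Tools from the literature

We write $(f,g)=\operatorname{Re}\int f\bar g$ and $L^r(I)=L^r(I\times\mathbb R^d)$. The energy is $E(f)=\frac12\|\nabla f\|_2^2-\frac1p\|f\|_p^p$ and the momentum is $\mathcal P(f)=\operatorname{Im}\int\bar f\nabla f$. The sharp Fourier cutoff to $|\xi|\le M$ is $S_M$, and $P_j$ $(j\ge0)$ are smooth Littlewood–Paley projections. We use
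$$\|\langle y\rangle^{-2}f\|_2^2\lesssim\mathcal E(f),\qquad \|f\|_p^p\lesssim\|f\|_2^{4/d}\mathcal E(f),\tag{2.1}$$
$$|F'(z+w)-F'(z)|\lesssim|z|^{4/d-1}|w|+1_{d\le3}|w|^{4/d}.\tag{2.2}$$
For $d\ge4$ the left side of (2.2) is also $O(|w|^{4/d})$.

We use the standard $L^2$ and $H^1$ Cauchy theory [C, KV] and the following two facts.

**(S) Stability.** Let $V$ solve (1.1) on $I$ up to an error, with $\|V\|_{L^p(I)}^p\le S$. Suppose the error in $L^1L^2+L^{p'}$ and a perturbation of the data in $L^2$ have total size $\rho\le e^{-2C(1+S)}$. Then the exact solution exists on $I$ and is within $e^{C(1+S)}\rho$ of $V$ in $L^\infty L^2\cap L^p$. This is the Strichartz estimate on $O(1+S)$ subintervals.

**(W) Weinstein's coercivity** [W]. If $\|f-Q\|_{H^1}$ is small, there is a composition $\mathsf g$ of a scaling, a translation and a phase, close to the identity, such that
$$\|f-\mathsf gQ\|_{H^1}^2\lesssim E(f)_++(\|f\|_2^2-\|Q\|_2^2)_+ .$$
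The general case follows from the case $\|f\|_2=\|Q\|_2$ by multiplying $f$ by a constant.

### The Merle–Raphaël theory

Facts (M1)–(M4) are taken from [MR2], in particular Propositions 1, 2, 4, 5 and Lemmas 2, 5. They are also reviewed in [F, §1] and [MMSZ]. Given a small $\eta>0$, we take the two small parameters of [MR2] much smaller than $\eta$. Constants may depend on $\eta$. We fix $\eta$ once and for all, except in §4.5.

**(M1) Profiles.** For small $b$,
$$Q_b=\varphi(|b||y|)\rho_b(y)e^{-ib|y|^2/4}.$$
Here $\rho_b$ is radial, positive and uniformly bounded, and solves
$$\Delta\rho_b-\rho_b+\tfrac14b^2|y|^2\rho_b+\rho_b^{p-1}=0\quad\text{in }|b||y|<r_3 .$$
The smooth cutoff $\varphi$ equals $1$ on $[0,r_1]$ and vanishes beyond $r_3$, where $r_1<r_3<2$. For some $c=c(d)>0$, the map $b\mapsto e^{c\langle y\rangle}Q_b$ is $C^1$ with values in $C^2$. Moreover
$$Q_0=Q,\qquad \partial_bQ_b|_{b=0}=-\tfrac i4|y|^2Q,\qquad \|Q_b\|_2^2-\|Q\|_2^2\sim b^2 .$$

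The cutoff is at our disposal. We fix $r_2\in(r_1,r_3)$ and take
$$\varphi(r)=\big(1+e^{1/(r_2-r)-1/(r-r_1)}\big)^{-1}\ \text{ on }(r_1,r_2),\qquad\varphi=0\ \text{ on }[r_2,\infty).$$
All positive powers of $\varphi$ are of Gevrey class 2, and $|\varphi^{(j)}|\lesssim_{j,\alpha}\varphi^{\alpha}$ for $0<\alpha<1$. Fix $c_0=c_0(d)>0$ with $|Q_b|^{\nu/2}\lesssim e^{-2c_0|y|}$.

**(M2) Radiation.** For $b>0$ there is a bounded radial $\zeta_b$ with $\nabla\zeta_b\in L^2$ and
$$(\Delta-1+ib\Lambda)\zeta_b=\Psi_b:=-(\Delta-1+ib\Lambda)Q_b-F(Q_b).$$
The number $\Gamma=\Gamma_b=\lim_{|y|\to\infty}|y|^d|\zeta_b|^2$ satisfies
$$e^{-(1+\eta)\pi/b}\le\Gamma\le e^{-(1-\eta)\pi/b}.$$
Let $\tilde\zeta$ be $\zeta_b$ smoothly cut off at scale $A=e^{c_\eta/b}\le\Gamma^{-\eta}$. The bounds on $\zeta_b$, together with its equation, give
$$\|\langle y\rangle^2\tilde\zeta\|_{H^2}+\|\langle y\rangle\partial_b\tilde\zeta\|_{H^1}\le\Gamma^{1/2-\eta},\qquad \|e^{-c_0\langle y\rangle/2}\tilde\zeta\|_{H^2}\le\Gamma^{1/2}.$$

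**(M3) Differential inequalities.** A function $U$ close to the orbit of $Q$ has locally unique parameters $(\lambda,x,\gamma,b)$ such that
$$W(y):=\lambda^{d/2}e^{-i\gamma}U(x+\lambda y)=Q_b+\varepsilon,\qquad(\varepsilon,Z)=0\ \text{ for }Z\in\{|y|^2Q_b,\ yQ_b,\ i\Lambda Q_b,\ i\Lambda^2Q_b\}.$$
They depend on $U$ in a locally Lipschitz way. Put
$$ds=dt/\lambda^2,\qquad \mathcal E=\mathcal E(\varepsilon),\qquad \mathcal D=\Gamma+\mathcal E(\varepsilon-\tilde\zeta).$$
For $b>0$ the Lyapunov functional is
$$\mathcal J=\int\chi_A|W|^2-\|Q\|_2^2-j(b)-c_1b\,(\varepsilon,i\Lambda\tilde\zeta).$$
Here $\chi_A$ is a bump at scale $A$, the function $j$ has bounded derivative, and
$$f(b):=\|Q_b\|_2^2-\|Q\|_2^2-j(b)=(d_1+o(1))b^2,\qquad d_1>0 .$$
Suppose that $b>0$, that $b+\|\varepsilon\|_{H^1}$ is small, and that $E(W)=0$ and $\mathcal P(W)=0$. Then along (1.1),
$$b_s\ge c\mathcal E-\Gamma^{1-\eta},\qquad|\lambda_s/\lambda+b|\lesssim\mathcal E+\Gamma^{1-\eta},$$
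$$\mathcal J_s\le-cb\mathcal D,\qquad\mathcal J\ge f(b)+c\mathcal E-\Gamma^{1/2}.$$

We fix a small $\delta>0$, and then $\alpha^*\ll\delta^2$. The *tube* is the set $|b|+\|\varepsilon\|_{H^1}<\delta$.

**(M4) Late states.** If $u_0\in\mathcal L$, there are times $t_0$ at which $b_0=b(t_0)>0$ is arbitrarily small and, with $s_0=e^{2/b_0}$,
$$\|\varepsilon\|_2<\delta/4,\qquad\mathcal E<\Gamma^{1/2},\qquad\mathfrak e:=|E(W)|+|\mathcal P(W)|<\Gamma,\qquad\lambda<e^{-s_0}.\tag{I}$$

We set $s(t_0)=s_0$ and write $L=\log s$ and $L_0=\log s_0$. Thus $b_0=2/L_0$.

## 3. Collapse under a force

Let $U\in C_tH^1$ stay in the tube and solve
$$iU_t+\Delta U+F(U)=G,\qquad G\in L^1_{loc}H^1 .$$
We keep the letter $G$ for the renormalized force $\lambda^{2+d/2}e^{-i\gamma}G(x+\lambda y)$. Then
$$W_s=i(\Delta W+F(W))-iG+\tfrac{\lambda_s}\lambda\Lambda W+\tfrac{x_s}\lambda\cdot\nabla W-i\gamma_sW.\tag{3.1}$$

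Let $\Omega_0$ be the maximum of $|(iG,\psi)|$ over $\psi\in\{Z,\ W,\ i\nabla W,\ \Delta W+F(W)\}$, with $Z$ as in (M3). For $b>0$, let $\Omega$ be the maximum over these $\psi$ together with $\chi_AW$ and $i\Lambda\tilde\zeta$.

**Lemma 3.1.** *We have*
$$|\lambda_s/\lambda|+|x_s/\lambda|+|\gamma_s-1|\lesssim|b|+\mathcal E^{1/2}+\max_Z|(iG,Z)|,\tag{3.2}$$
$$|(\|U\|_2^2)_s|+\lambda^2|E(U)_s|+\lambda|\mathcal P(U)_s|\lesssim\Omega_0.\tag{3.3}$$
*On intervals where $b>0$,*
$$b_s\ge c\mathcal E-\Gamma^{1-\eta}-C(\mathfrak e+\Omega_0),\tag{3.4}$$
$$\log\frac{\lambda(s')}{\lambda(s)}=-\int_s^{s'}\big(b+O(\Gamma^{1-\eta})\big)+O\Big(b(s')+\int_s^{s'}(\mathfrak e+\Omega_0)\Big),\tag{3.5}$$
$$\mathcal J_s\le-cb\mathcal D+Cb^{-2}(\mathfrak e+\Omega),\tag{3.6}$$
$$c\mathcal E-\Gamma^{1/2}-C\mathfrak e\le\mathcal J-f(b)\le CA^2\mathcal E^{1/2}.\tag{3.7}$$

*Proof.* Estimate (3.3) is a direct computation.

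Differentiate the orthogonality conditions using (3.1). This gives a uniformly invertible linear system, whose solution is
$$(\lambda_s/\lambda,\ x_s/\lambda,\ \gamma_s,\ b_s)=\mathbf X(b,\varepsilon)+O\big(\max_Z|(iG,Z)|\big).$$
Here $\mathbf X$ is the value for $G=0$. It equals $(0,0,1,0)+O(|b|+\mathcal E^{1/2})$ and is uniformly Lipschitz in $\varepsilon\in H^1$. This proves (3.2).

Regard $\mathcal J$ as a function of $(b,W)$. Its $b$-derivative is $O(b^{-2})$ and its $W$-gradient is $2\chi_AW-c_1b\,i\Lambda\tilde\zeta$. Hence
$$\mathcal J_s=Y(b,\varepsilon)+O(b^{-2}\Omega),$$
where $Y$ is the value for $G=0$. After integration by parts, $Y$ is Lipschitz in $\varepsilon\in H^1$ with constant $O(b^{-2})$. This uses (M2) and the boundedness of $y\cdot\nabla\chi_A$.

At $Q$, the gradients of $E$ and $\mathcal P$ are $-Q$ and $-2i\nabla Q$. Together with the directions $Z$ they are linearly independent. The inverse function theorem therefore gives $\varepsilon'$ satisfying the orthogonality conditions and
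$$E(Q_b+\varepsilon')=0,\qquad \mathcal P(Q_b+\varepsilon')=0,\qquad\|\varepsilon-\varepsilon'\|_{H^1}\lesssim\mathfrak e .$$
Apply (M3) at $(b,\varepsilon')$ and use the Lipschitz bounds. This gives (3.4), (3.6), the lower bound in (3.7), and
$$|\lambda_s/\lambda+b|\lesssim\mathcal E+\Gamma^{1-\eta}+\mathfrak e+\Omega_0 .$$
Bounding $\int\mathcal E$ by (3.4) gives (3.5). The upper bound in (3.7) follows from (2.1). ∎

**Proposition 3.2.** *Assume the first three conditions in (I), with $b_0$ small. Assume that on an interval starting at $s_0$,*
$$|b|+\|\varepsilon\|_{H^1}\le\delta,\qquad b\ge\frac1L,\qquad\lambda(s')\le2\lambda(s)\exp\Big(-\int_s^{s'}\frac1{2L}\Big)\quad(s\le s'),\tag{H}$$
$$\Omega\le L^{-7}\mathcal D+\omega,\qquad\omega\ge0,\qquad\int L^6\omega\,ds\le1.\tag{F}$$
*Then on that interval:*

1. *(H) holds with $\delta/2$, $3/(2L)$ and $11/10$ in place of $\delta$, $1/L$ and the prefactor $2$.*
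2. *$\sup L^5\mathfrak e+\int\big(L^5(\mathfrak e+\Omega)+\mathcal D/L\big)ds\lesssim1$.*
3. *$b^2+\mathcal E\lesssim L^{-2}$. For $s\ge2s_0$, the interval $[s/2,s]$ contains a "good time", at which $\mathcal E\le s^{-1/2}$.*
4. *If the interval is $[s_0,\infty)$, then $\limsup_{s\to\infty}|bL-\pi|\le10\eta$.*

*Proof.* By (H), $\Gamma\ge s^{-4}$ and $A\le s^{4\eta}$. By (3.3) and the almost monotonicity of $\lambda$,
$$\mathfrak e(s)\lesssim\frac{\lambda(s)}{\lambda(s_0)}\mathfrak e(s_0)+\int_{s_0}^s\frac{\lambda(s)}{\lambda(s')}\Omega_0(s')\,ds'.\tag{3.8}$$
Put $B=\sup L^5\mathfrak e+\int L^5(\mathfrak e+\Omega)$. By (H),
$$\int_{s\ge s'}L(s)^5\frac{\lambda(s)}{\lambda(s')}\,ds\lesssim L(s')^6,$$
so $B\lesssim1+\int L^6\Omega\lesssim1+\int\mathcal D/L$. Since $\mathcal J$ is bounded, (3.6) gives $\int\mathcal D/L\lesssim1+L_0^{-3}B$. This proves 2. It also gives
$$\mathcal J(s)\le\mathcal J(s')+CL(s')^{-3}\qquad(s'\le s).\tag{3.9}$$

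Taking $s'=s_0$ and using (3.7), we get $b^2+\mathcal E\lesssim L_0^{-2}$. The mass changes by $O(L_0^{-5})$, so $\|\varepsilon\|_2\le\delta/3$. This improves the first bound in (H).

Let $2\le\beta\le\pi(1-3\eta)$. Where $b\le\beta/L$ we have $\Gamma^{1-\eta}\le s^{-1-\eta}$. On any interval $[s',s]$ on which $b\le\beta/L$, (3.4) therefore gives
$$b(s)\ge b(s')-CL(s')^{-5}.$$
Consequently, once $b\ge\beta/L$ at some time, $b\ge\beta/L-CL^{-5}$ at all later times. With $\beta=2$ this improves the second bound in (H). Then (3.5) improves the third.

On $[s_0,\infty)$, the inequality $b<\beta/L$ cannot hold for all large $s$, since $b$ would then be bounded away from zero. Thus $\liminf bL\ge\pi(1-3\eta)$.

Finally, by 2 there is $s'\in[s/2,s]$ with $\mathcal D(s')\lesssim L/s$. At this time
$$b\le(1+\eta+o(1))\pi/L,\qquad\mathcal E\le2\mathcal D+2\Gamma^{1-2\eta}\le s^{-1/2}.$$
By (3.7) and (3.9),
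$$f(b(s))+c\mathcal E(s)\le f(b(s'))+O(L^{-3}).$$
This proves 3 and 4. ∎

For conclusion 4, condition (I) serves only to make constants uniform. It suffices that (H) and (F) hold for all large $s$.

## 4. Proof of Theorem A

### 4.1. Two lemmas

Let $\|g\|_{V^2(I)}$ be $\|g\|_{L^\infty L^2}$ plus the $2$-variation of $e^{-it\Delta}g(t)$ in $L^2$. For right-continuous $g$, this norm controls all Strichartz norms with time exponent greater than $2$. If $iz_t+\Delta z=f$, then [HHK]
$$\|z\|_{V^2}\lesssim\|z(t_0)\|_2+\sup_{\|g\|_{V^2}\le1}\Big|\int(f,g)\,dt\Big|.\tag{4.1}$$

**Lemma 4.1.** *There is $\theta_0=\theta_0(d)>0$ with the following properties. Let $g$ have frequencies $|\xi|\sim N$.*

(a) *If $f$ has frequencies $|\xi|\lesssim M\le N$, then $\|fg\|_{L^{p/2}(I)}\lesssim(M/N)^{\theta_0}\|f\|_{V^2}\|g\|_{V^2}$.*

(b) *If $|I|\lesssim1$, $N\ge1$ and $\|U\|_{V^2}+\|U\|_{L^\infty H^1}\lesssim1$, then*
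$$\|Ug\|_{L^{p/2}(I)}+\||U|^{2/d}g\|_{L^2(I)}\lesssim N^{-\theta_0}\|g\|_{V^2}.$$

*Proof.* (a) Normalize so that $N=1$, $M\ll1$ and both norms are $1$. First let $f,g$ be free waves. Tao's bilinear theorem [T] states that free waves with bounded, separated frequency supports satisfy $\|fg\|_{L^r}\lesssim1$ for $r>\frac{d+3}{d+1}$. (For $d=1$ this is elementary.) Choose such an $r<p/2$. Interpolating with
$$\|fg\|_{L^p}\le\|f\|_{L^\infty}\|g\|_{L^p}\lesssim M^{d/2}$$
gives the bound $M^c$.

In general, stop each time $e^{-it\Delta}f$ has moved by $\rho$. This gives a piecewise free wave $f'$ with $O(\rho^{-2})$ pieces, $\|f'\|_{V^2}\lesssim1$ and $\|f-f'\|_{L^\infty L^2}\le\rho$. Interpolation between Strichartz norms gives $\|f-f'\|_{L^p}\lesssim\rho^c$. Treat $g$ in the same way. Then $\|fg\|_{L^{p/2}}\lesssim\rho^c+\rho^{-4}M^c$, and we take $\rho$ to be a small power of $M$.

(b) Split $U$ at frequency $N^{1/2}$. Use (a) for the low part. By Sobolev embedding the high part is $O(N^{-c})$ in $L^p(I)$. For the second norm, apply Hölder's inequality to
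$$|U|^{4/d}|g|^2=|Ug|^\nu|U|^{4/d-\nu}|g|^{2-\nu},$$
and decrease $\theta_0$. ∎

A *core function* is a fixed complex multiple of $F(Q_b)$, or a fixed differential operator with complex polynomial coefficients applied to $Q_b$.

**Lemma 4.2.** *Every core function satisfies $|\phi|\lesssim|Q_b|^{1-\nu/2}$. If $b\ge1/L$ and $K\ge L^3$, then*
$$\|(1-S_{K/2})\psi\|_{H^3}\lesssim\Gamma^2\qquad\text{for }\psi=\phi,\ F'(Q_b)\phi,\ \tilde\zeta,\ \Lambda\tilde\zeta.$$

*Proof.* Let $|b||y_0|\le r_2$. By Harnack's inequality, $\rho_b/\rho_b(y_0)$ is bounded above and below on $B(y_0,2)$. There it solves an analytic elliptic equation with uniformly controlled coefficients. Interior analyticity gives, for each fixed $m>0$,
$$|\partial^\alpha\rho_b^m|\le C^{|\alpha|+1}\alpha!\,\rho_b^m .$$
The factor $e^{-ib|y|^2/4}$ obeys analytic bounds too, because $|b||y|\le2$. The properties of $\varphi$ and the exponential decay of $Q_b$ now give the pointwise estimate.

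They also show that $\phi$, $F'(Q_b)\phi$ and $\Psi_b$ are Gevrey 2 functions supported in $|y|\le2/b$, with norms $O(b^{-C})$. So their Fourier transforms are $O(b^{-C}e^{-c|\xi|^{1/2}})$. Their tails beyond frequency $K/8$ are smaller than any power of $1/s$.

In the variable $r=|\xi|$, the equation for $\zeta_b$ reads
$$-(1+r^2)\hat\zeta_b-ib(\tfrac d2+r\partial_r)\hat\zeta_b=\hat\Psi_b .$$
Thus $\big|\partial_r|r^{d/2}\hat\zeta_b|\big|\le b^{-1}r^{d/2-1}|\hat\Psi_b|$. Since $\nabla\zeta_b\in L^2$, we may integrate from infinity, and $\hat\zeta_b$ has the same decay.

Finally, multiplication by a bump at scale $A$ moves frequencies by at most $1$, up to an error $O(A^{-n})$ for every $n$. Since $\Gamma\ge s^{-4}$ and $A=e^{c_\eta/b}\le s$, the claim follows. ∎

### 4.2. The decomposition

Let $u$ have data $u_0$, and fix $t_0$ as in (M4). Put $w_j=\log^\sigma(j+e)$, so that $\|f\|_{X^\sigma}^2\sim\sum w_j^2\|P_jf\|_2^2$.

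For $v_0$ close to $u_0$, the solution $v$ exists on $[0,t_0]$ by (S). We have $|F(v)-F(u)|\lesssim(|u|+|v|)^{4/d}|v-u|$. On an interval $J$ with left endpoint $t'$, (4.1) and Lemma 4.1(a) give
$$\|P_k(v-u)\|_{V^2}\lesssim\|P_k(v-u)(t')\|_2+\||u|+|v|\|_{L^p(J)}^{4/d}\sum_j2^{-\theta_0|j-k|}\|P_j(v-u)\|_{V^2}.$$
Subdivide $[0,t_0]$ and sum with the weights $w_k$. Here and below the unweighted square sums are finite by the Strichartz and Littlewood–Paley inequalities, and one first uses truncated weights. We obtain
$$\epsilon_1:=\|v(t_0)-u(t_0)\|_{X^\sigma}\le C(u,t_0)\|v_0-u_0\|_{X^\sigma}.$$
So $\epsilon_1$ may be taken as small as we like after $t_0$ is fixed.

Let $\Pi(t)=\pi_0(D/N(t))$, where $\pi_0$ is smooth and real, vanishes on $|\xi|\le1$, and equals $1$ on $|\xi|\ge2$. Define $z,h,U$ by
$$iz_t+\Delta z+\Pi\big[F(v)-F(v-\Pi z)\big]=0,\qquad z(t_0)=v(t_0)-u(t_0),$$
$$h=\Pi z,\qquad U=v-h .$$
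Then $U$ solves the forced equation with
$$G=-(1-\Pi^2)R-i\Pi_tz,\qquad R=F(U+h)-F(U).\tag{4.2}$$

We choose $N$ inductively from the parameters of $U$. Let $\kappa=\max(4,2/\theta_0)$, $\lambda_n=\lambda(t_n)$, $L_n=\log s(t_n)$, and
$$I_n=[t_n,t_{n+1}],\qquad t_{n+1}=t_n+\lambda_n^2 .$$
Set $N(t_0)=L_0^\kappa/\lambda_u(t_0)$, where $\lambda_u$ is the scale of $u$. Let $N$ be affine on $I_n$, with $N(t_{n+1})=L_n^\kappa/\lambda_n$.

Thus $\Pi$ is prescribed on $I_n$ at time $t_n$, and the equation for $z$ is locally well posed in $L^2$ by the usual contraction. The force $G$ has bounded frequencies, and $U(t_0)=u(t_0)+(1-\Pi)z(t_0)$. Hence $U\in C_tH^1$, and $U(t_0)$ satisfies (I) if $\epsilon_1$ is small.

We bootstrap (H) together with $\|z\|_{L^p\cap L^\infty L^2}\le\epsilon_1^{1/2}$. In renormalized variables,
$$|(iG,Z)|\lesssim\|h\|_p+\|h\|_p^{p-1}+|N_s/N|\,\|z\|_2 .$$
So (3.2) and induction on $n$ show that on $I_n$,
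$$\lambda/\lambda_n=1+O(\delta),\qquad|x(t)-x(t_n)|\lesssim\lambda_n,\qquad|N_s/N|\lesssim1,\qquad K:=N\lambda\sim L^\kappa .$$
The equation gives $\|U\|_{V^2(I_n)}\lesssim1$. By (I) and (H), $\lambda\le e^{-\sqrt s}$. Therefore
$$w_j\gtrsim L^\sigma\quad\text{whenever }2^j\gtrsim N(t).\tag{4.3}$$

**Lemma 4.3.** *We have $\|z\|_{L^p\cap L^\infty L^2}\lesssim\epsilon_1$ and $\|h(t)\|_2\lesssim\epsilon_1L^{-\sigma}$. In renormalized variables,*
$$\int L^{2\sigma-1}\mathcal H\,ds\lesssim\epsilon_1^2,\qquad\mathcal H:=\|e^{-c_0|y|}h\|_2^2+\|h\|_p^p+\|\Pi_sz\|_2^2.\tag{4.4}$$
*The same holds with any positive constant in place of $c_0$.*

*Proof.* Let $a_j=\|P_jz\|_{V^2}$, taken over the whole bootstrap interval. Uniformly in $t$, the function $|\Pi(t)P_jg|$ is dominated by the convolution of $|P_jg|$ with $C2^{jd}\langle2^jx\rangle^{-d-1}$. By translation invariance, Lemma 4.1 therefore applies with $\Pi$ inserted.

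Put $\beta_{nj}=(2^j\lambda_n)^{-\theta_0}$ if $2^j\lambda_n\ge cL_n^\kappa$, and $\beta_{nj}=0$ otherwise. In the second case $\Pi P_j=0$ on $I_n$. Since $|R|\lesssim(|U|^{4/d}+|h|^{4/d})|h|$, (4.1) and Lemma 4.1 give
$$a_k\lesssim\|P_kz(t_0)\|_2+\|h\|_{L^p}^{4/d}\sum_j2^{-\theta_0|j-k|}a_j+\sum_{n,j}\beta_{nk}\beta_{nj}a_j .$$
We have
$$w_k\beta_{nk}\beta_{nj}\lesssim\beta_{nk}^{1/2}\beta_{nj}^{1/2}w_j,\qquad\sum_j\beta_{nj}^{1/2}\lesssim L_0^{-1},\qquad\sum_n\beta_{nj}^{1/2}\lesssim1 .$$
For the last bound, let $n^*$ be the last index that contributes. By (H) the sum is $O(L_{n^*}L_{n^*}^{-\kappa\theta_0/2})=O(1)$. Schur's test and absorption now give
$$\sum_jw_j^2a_j^2\lesssim\epsilon_1^2 .$$

The bounds on $z$ and $\|h\|_2$ follow from this, the Littlewood–Paley inequality and (4.3). So does $\int L^{p\sigma}\|h\|_p^p\,ds\lesssim\epsilon_1^p$.

Next apply Lemma 4.1(b) with a fixed exponential weight in place of $U$. By Schur's test,
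$$\int L^{2\sigma}\|e^{-c_0|y|}h\|_2^2\,ds\lesssim\sum_n\Big(\sum_j\beta_{nj}w_ja_j\Big)^2\lesssim\epsilon_1^2 .$$
Finally, $\|\Pi_sz\|_2^2\lesssim\sum_{2^j\sim N}a_j^2$. By (H), $\int_{\{N\sim2^j\}}ds/L\lesssim1$ for each $j$. This gives the remaining term of (4.4). ∎

### 4.3. The work of the force is quadratic

**Lemma 4.4.** *For $s^{-1}\le\theta\le1$,*
$$\Omega\lesssim K^2\big(\theta\mathcal D+\theta^{-p}\mathcal H\big).$$
*The same bound holds for $|(iG,\chi W)|$ whenever $\chi$ is a translate of a fixed bump at scale at least $A$, and $\chi Q_b=Q_b$.*

*Proof.* We work in renormalized variables. Put
$$\mathcal N(\psi)=\|e^{-c_0|y|}\psi\|_2^2+\|\psi\|_p^p+\|(1-S_K)\psi\|_{H^1}^2 .$$
By (2.1), $\mathcal N(\varepsilon-\tilde\zeta)\lesssim\mathcal D$. By (M2) and Lemma 4.2, $\mathcal N(\tilde\zeta)\lesssim\Gamma$; here we use $p(\frac12-\eta)\ge1$. Hence $\mathcal N(\varepsilon)\lesssim\mathcal D$.

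We have
$$|R|\lesssim e^{-2c_0|y|}|h|+(|\varepsilon|+|h|)^{p-2}|h|.$$
Both $\Pi^2$ and $\Pi_s$ vanish on frequencies below $K$. So (4.2), Hölder's inequality and Young's inequality give, whenever $\mathcal N(\psi)\lesssim1$,
$$|(iG,\psi)|\lesssim\theta\big(\mathcal N(\psi)+\mathcal D\big)+\theta^{-p}\mathcal H.\tag{4.5}$$

Each test function in $\Omega$ is a sum of core functions and functions of the following three kinds.

* *$\varepsilon$ and $\chi\varepsilon$.* Both have $\mathcal N\lesssim\mathcal D$. Indeed, for every $n$,
$$\|(1-S_K)(\chi\varepsilon)\|_{H^1}\lesssim\|(1-S_{K/2})\varepsilon\|_{H^1}+A^{-n}.$$
* *$i\nabla\tilde\zeta$, $\Delta\tilde\zeta$ and $i\Lambda\tilde\zeta$.* These satisfy $\mathcal N(K^{-2}\psi)\lesssim\Gamma$, by (M2) and Lemma 4.2.
* *$i\nabla(\varepsilon-\tilde\zeta)$, $\Delta(\varepsilon-\tilde\zeta)$ and $F(W)-F(Q_b)$.* Since $G=S_{2K}G$, we may replace $\psi$ by $S_{2K}\psi$. Bernstein's inequality and $|F(W)-F(Q_b)|\lesssim|Q_b|^{4/d}|\varepsilon|+|\varepsilon|^{p-1}$ give $\|S_{2K}\psi\|_{H^1}\lesssim K^2\mathcal D^{1/2}$.

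In all three cases, apply (4.5) to $K^{-2}\psi$.

It remains to treat a core function $\phi$. Since $F'(Q_b)$ is symmetric,
$$(G,\phi)=-(R-F'(Q_b)h,\phi)-(h,F'(Q_b)\phi)+(R,\Pi^2\phi)-(i\Pi_sz,\phi).$$
The last three terms see only frequencies above $K$ of $\phi$ or $F'(Q_b)\phi$. By the proof of Lemma 4.2 they are $O(s^{-5})$, which is $O(\theta\Gamma)$.

For the first term put $w=|\varepsilon|+|h|$. By (2.2) and $|\phi|\lesssim|Q_b|^{1-\nu/2}$,
$$|\phi|\,|R-F'(Q_b)h|\lesssim e^{-2c_0|y|}w|h|+w^{p-1}|h| .$$
The integral of the right side is $O(\theta\mathcal D+\theta^{-p}\mathcal H)$. ∎

Choose
$$\theta=L^{-2\kappa-8},\qquad B_0=(p+1)(2\kappa+8),\qquad\sigma=(B_0+7)/2 .$$
These exponents depend only on $d$. Then $\Omega\le L^{-7}\mathcal D+L^{B_0}\mathcal H$, so (4.4) gives (F). Proposition 3.2 and Lemma 4.3 close the bootstrap.

On bounded $s$-intervals, $U$ stays bounded in $H^1$ and $z$ in $L^p$. So the solution continues for all $s\ge s_0$. By (H), $T=t_0+\int\lambda^2ds$ is finite. Since $\|W\|_p\sim1$, we have $\|v\|_{L^p([t_0,T))}=\infty$, and $T$ is the blow-up time. By (3.2) and (H), $x(t)$ converges, and $|x(t)-x(T)|\lesssim L\lambda$.

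### 4.4. The residual profile

By the Hausdorff–Young inequality,
$$\|\partial_s(e^{-it\Delta}S_Mv)\|_2\lesssim(M\lambda)^{2/p}(1+\|h\|_p^p),$$
where $h$ is renormalized. Hence $v(t)$ converges weakly to some $v^*$, and
$$\big|\|S_Mv(t)\|_2-\|S_Mv^*\|_2\big|\lesssim L(M\lambda(t))^{2/p}.$$
Let $t\to T$ along good times, with $M=s^{-1/8}/\lambda$. Then $\|(1-S_M)v(t)\|_2\to\|Q\|_2$. Therefore
$$\|v^*\|_2^2=\|v_0\|_2^2-\|Q\|_2^2 .$$

Now consider $v(t)$ minus the rescaled $Q$, for all $t\to T$. It converges weakly to $v^*$. Its squared norm tends to $\|v_0\|_2^2-\|Q\|_2^2$, because $b$, $\mathcal E$ and $\|h\|_2$ tend to $0$. So the convergence is strong.

Fix a late good time $t$. Let $\chi$ be a bump of radius $r=\lambda(t)^{1/2}$ centred at $x(T)$. At all later times $\chi=1$ on the support of the rescaled $Q_b$, and
$$\Big|\partial_s\int\chi|U|^2\Big|\lesssim\lambda/r+|(iG,\chi W)| .$$
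By Lemma 4.4, the integral of the right side from $s(t)$ to $\infty$ is $O(L^{-6})$. At time $t$ we have $\int\chi|U|^2\ge\|Q_b\|_2^2-Cs^{-1/4}$. Hence
$$\int\chi|v^*|^2\ge cb^2-O(L^{-6})\gtrsim L^{-2},\qquad\text{while}\quad r\le e^{-\sqrt s/2}.$$
By Hölder's inequality, $v^*$ lies in no Lebesgue space with exponent above $2$.

### 4.5. The constant $\sqrt{2\pi}$

Let $0<\eta'<\eta$, and decompose $U$ with the profiles belonging to $\eta'$. This requires only that $b$ and $\mathcal E$ be small. The two families of profiles agree up to $o(b)$, so the two sets of parameters agree up to $o(b)$ in renormalized units. Thus the last two bounds of (H), and the proof of (F), remain valid for large $s$.

Lemma 3.1 asks that $\|\varepsilon\|_{H^1}$ be small in terms of $\eta'$. By §4.4,
$$\|(1-S_{\sqrt\lambda})\varepsilon\|_{H^1}\to0 .$$
The remaining part $S_{\sqrt\lambda}\varepsilon$ is $O(\lambda^c)$ in $\dot H^1\cap L^p\cap L^\infty$. Removing it and restoring the orthogonality conditions changes $\mathbf X,Y,\mathcal J,\mathcal E,\mathcal D,\mathfrak e$ by $O(A^C\lambda^c)=O(s^{-10})$. So Lemma 3.1 holds for $\eta'$ with $\mathfrak e+s^{-10}$ in place of $\mathfrak e$, and the proof of conclusion 4 applies.

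Since $\eta'$ is arbitrary, $bL\to\pi$. By (3.5),
$$T-t=\int_s^\infty\lambda^2=(1+o(1))\frac{\lambda^2L}{2\pi},\qquad\log|\log(T-t)|=(1+o(1))L .$$
This proves Theorem A. ∎

## 5. A small wave that destroys the soliton

From now on $d\ge2$. For small $a>0$, let $\Phi$ be a positive radial minimizer of $E(f)+\frac12\|yf\|_2^2$ subject to $\|f\|_2=a$. It solves
$$\mathsf H\Phi+F(\Phi)=0,\qquad\mathsf H=\Delta-|y|^2+\varpi,$$
for some $\varpi\in\mathbb R$. As $a\to0$, we have $\varpi\to d$ and $\Phi/a\to\pi^{-d/4}e^{-|y|^2/2}$ uniformly. The maximum principle and Harnack's inequality give
$$\Phi\lesssim ae^{-|y|^2/4},\qquad|\partial^\alpha\Phi|\lesssim\langle y\rangle^{|\alpha|}\Phi .$$

Let $k\in2\pi\mathbb N$ be large. Let $n_1,n_2$ be the first two coordinate vectors, and put
$$n_3=n_1+n_2,\qquad\xi_j=kn_j,\qquad(c_1,c_2,c_3)=(1,1,-i).$$
With $\ell=\sqrt{1+4t^2}$ and $\tau=\frac12\arctan2t$, define
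$$\mathcal T_j\psi(t,x)=c_j\ell^{-d/2}e^{i(\xi_j\cdot x-|\xi_j|^2t+t|y|^2-\varpi\tau)}\psi(\tau,y),\qquad y=\frac{x-2\xi_jt}{\ell}.$$
This is the lens transform followed by a Galilean boost, and
$$(i\partial_t+\Delta)\mathcal T_j\psi+F(\mathcal T_j\psi)=\ell^{-2}\mathcal T_j\big[i\psi_\tau+\mathsf H\psi+F(\psi)\big].\tag{5.1}$$
So $H_j=\mathcal T_j\Phi$ $(j=1,2,3)$ and $H_0=e^{it}Q$ solve (1.1). Put $H=H_1+H_2+H_3$.

**Lemma 5.1.** *For each small $a$ there is $C$ such that the following holds for all large $k$. Every solution with $\|V(-k)-Q-H(-k)\|_2\le e^{-Ck}$ belongs to $L^p([-k,\infty))$, and so scatters.*

*Proof.* By (S), it suffices to take $V(-k)=Q+H(-k)$ and to prove $\|V\|^p_{L^p([-k,\infty))}\lesssim k$.

*Step 1: the collision.* Let $T_0\ge1$ be a constant, chosen below independently of $k$. Put
$$r=V-H_0-H,\qquad\mathcal R=F(H_0+H)-\sum_{j=0}^3F(H_j).$$
The four centres are at least $2k|t|$ apart. Also $(k|t|/\ell)^2\gtrsim k|t|-1$ for $|t|\le k$. For such $t$, therefore,
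$$\|\mathcal R(t)\|_2+\|Q|H(t)|^\nu\|_2\lesssim e^{-ck|t|}.$$
Apply (S) on consecutive unit intervals. On a unit interval near $t\in[-k,T_0]$ this gives
$$\|r\|_{L^\infty L^2\cap L^p}\lesssim_{T_0}k^{-1}e^{-|t|}.$$

The flow linearized at $H_0$ conserves $(r,H_0)$, because $F'(H_0)(iH_0)=iF(H_0)$. Hence
$$\frac d{dt}(r,H_0)=(i\mathcal R,H_0)+O\Big(\int Q|r|\big(|H|^\nu+|r|^\nu+|r|^{4/d}\big)\Big).$$
The error term integrates to $O(k^{-1-\nu})$.

In the main term put $t=t'/k$. Then
$$H_j=c_ja_je^{i\phi_j}+o(1),\qquad a_j=\Phi(x-2n_jt'),$$
where $\phi_j=k(x_j-t')$ for $j=1,2$, and $\phi_3=\phi_1+\phi_2$. The Riemann–Lebesgue lemma and dominated convergence give
$$k\,(r(T_0),H_0(T_0))\to-\iota,\qquad\iota=\iint Q\operatorname{Im}\langle F(Q+w)\rangle\,dx\,dt'.\tag{5.2}$$
Here $w=\sum_jc_ja_je^{i\phi_j}$, and $\langle\cdot\rangle$ is the average over $(\phi_1,\phi_2)\in\mathbb T^2$.

*Step 2: $\iota>0$.* Let $q=2/d$, so that $F(Q+w)=(Q+w)^{1+q}(Q+\bar w)^q$ for $|w|<Q$. In the Taylor expansion, the terms of order at most two have real averages. The only nonzero cubic averages are
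$$\langle w^2\bar w\rangle=2ia_1a_2a_3,\qquad\langle w\bar w^2\rangle=-2ia_1a_2a_3 .$$
Their coefficients are $\frac12(1+q)q^2Q^{p-4}$ and $\frac12(1+q)q(q-1)Q^{p-4}$. In the region $|x|+|t'|\le|\log a|^{2/3}$ we have $Q\ge a^{o(1)}$, and so
$$Q\operatorname{Im}\langle F(Q+w)\rangle=q(1+q)Q^{p-3}a_1a_2a_3+O(a^{4-o(1)}).$$

If $a_3=0$ the average is real, by the symmetry $\phi\mapsto-\phi$. So everywhere $|\operatorname{Im}\langle F(Q+w)\rangle|\lesssim a_3$. After a shift of phases, the same argument applies to $a_1$ and $a_2$. Thus
$$|\operatorname{Im}\langle F(Q+w)\rangle|\lesssim\min_ja_j\lesssim e^{-c(|x|^2+t'^2)},$$
and the complementary region contributes $O(a^4)$. Hence $\iota=(c_d+o(1))a^3$ with $c_d>0$.

*Step 3: after the collision.* For $t\ge T_0$ use the pseudoconformal transformation
$$V(t,x)=t^{-d/2}e^{i|x|^2/4t}\,\tilde V(-1/t,x/t).$$
Then $\tilde V$ solves (1.1), and
$$8E(\tilde V)=\|(x+2it\nabla)V\|_2^2-\tfrac{8t^2}p\|V\|_p^p .$$
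The right side is conserved for all $t$. For each $H_j$ it equals $\|xH_j(0)\|_2^2$, which is independent of $k$. At $t=-k$ the cross terms are exponentially small. So $E(\tilde V)\le C$, independently of $k$ and $T_0$.

Choose cutoffs with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ on $|y|\le k/2$ and $\chi_1=0$ on $|y|\ge k$. Let $\chi_3$ equal $1$ on $k/2\le|y|\le k$ and be supported in $k/4\le|y|\le3k/2$. All three have gradient $O(1/k)$. At time $-1/T_0$ the packets are centred at $2kn_j$. By Step 1, at that time,
$$\|\chi_1\tilde V\|_2^2=\|Q\|_2^2-\frac{2\iota+o(1)}k,\qquad\|\chi_2\tilde V\|_2^2=3a^2+o(1),\qquad\|\chi_3\tilde V\|_2=O(1/k).$$

Bootstrap the bound $\|\nabla\tilde V\|_2^2\le A_0k$ on $[-1/T_0,0]$. The local mass identity first gives
$$\|\chi_3\tilde V\|_2\lesssim T_0^{-1}\sqrt{A_0/k}+O(1/k).$$
It then shows that $\|\chi_1\tilde V\|_2^2$ changes by at most $CA_0/(kT_0^2)+o(1/k)$. If $T_0$ is large in terms of $A_0$ and $\iota$, we conclude that
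$$\|\chi_1\tilde V\|_2^2\le\|Q\|_2^2-\iota/k,\qquad\|\tilde V\|_{L^2(|y|\ge k/2)}\le2a.\tag{5.3}$$

We have $1-\chi_1^p\lesssim\chi_2^2$, and
$$\int\chi_2^2|\tilde V|^p\lesssim\|\tilde V\|_{L^2(|y|\ge k/2)}^{4/d}\big(\|\nabla(\chi_2\tilde V)\|_2^2+k^{-2}\big).$$
For $d\ge3$ this follows from the Hölder and Sobolev inequalities. For $d=2$, apply $W^{1,1}\subset L^2$ to $\chi_2|\tilde V|^2$. With (5.3) and the sharp Gagliardo–Nirenberg inequality, we get
$$C\ge E(\chi_1\tilde V)+\tfrac14\|\nabla(\chi_2\tilde V)\|_2^2\ge\frac{c\iota}k\|\nabla(\chi_1\tilde V)\|_2^2+\tfrac14\|\nabla(\chi_2\tilde V)\|_2^2 .$$
So $\|\nabla\tilde V\|_2^2\le C'k/\iota$, in particular at the initial time. Choose $A_0=2C'/\iota$, then $T_0$, then $k$. The bootstrap closes, and
$$\|V\|_{L^p([T_0,\infty))}^p=\|\tilde V\|^p_{L^p([-1/T_0,0])}\lesssim k .$$
Step 1 gives the same bound on $[-k,T_0]$. ∎

We need a version of $H$ that vanishes near the core before the collision. Write $\delta_k=e^{-ck^{3/2}}$, where $c>0$ may decrease from line to line.

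**Lemma 5.2.** *There is a smooth $h$, defined for $t\le-k/2$ and supported in $\Sigma_t=\{k|t|\le|x|\le4k|t|\}$, such that*
$$\|h\|_2\le2a,\qquad\|h(-k)-H(-k)\|_2\le\delta_k,$$
$$|h|+k^{-1}|\nabla h|\lesssim|t|^{-d/2},\qquad|h|^{4/d-1}|\nabla h|\lesssim kt^{-2}.$$
*Its error $\mathsf e=ih_t+\Delta h+F(h)$ satisfies $\|\mathsf e\|_{H^1}\le\delta_k|t|^{-3}$.*

*Proof.* Let $\chi$ be a cutoff of the same form as $\varphi$, equal to $1$ on $|y|\le k/20$ and to $0$ on $|y|\ge k/10$. Put
$$\Phi_0=\chi\Phi,\qquad\Phi_1=\mathsf H\Phi_0+F(\Phi_0),\qquad\psi=\Phi_0+i\tau'\Phi_1,\qquad\tau'=\tau+\tfrac\pi4=O(1/|t|).$$
The real function $\Phi_1$ is supported in $k/20\le|y|\le k/10$. There $\Phi_0$, $\Phi_1$ and their derivatives are $O(e^{-ck^2}\Phi_0^\alpha)$ for every $\alpha<1$. Also $|\psi|\ge\Phi_0$, and
$$i\psi_\tau+\mathsf H\psi+F(\psi)=i\tau'\mathsf H\Phi_1+F(\Phi_0+i\tau'\Phi_1)-F(\Phi_0).$$
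By (2.2) this is $O(\tau'e^{-ck^2})$ in $H^1$. Take $h=\sum_j\mathcal T_j\psi$. The three summands have disjoint supports, so all the claims follow from (5.1). ∎

## 6. Proof of Theorem B

### 6.1. The aiming problem

Fix $t_0$ as in (M4), then $a$ small, then $k$ large. The scale $\mu$ will tend to $0$. For $(t_*,x_*,\gamma_*)\in(t_0,\infty)\times\mathbb R^d\times\mathbb R$, put
$$h_*(t,x)=e^{i\gamma_*}\mu^{-d/2}\,h\Big(-k+\frac{t-t_*}{\mu^2},\frac{x-x_*}\mu\Big),$$
and let $\mathsf e_*$ be its error. For $\vartheta\in[0,1]$, solve
$$iU_t+\Delta U+F(U)=G:=\vartheta\big[F(U)+F(h_*)-F(U+h_*)-\mathsf e_*\big],\qquad U(t_0)=u(t_0).$$
This problem is locally well posed in $H^1$, with continuous dependence on all parameters. For $\vartheta=1$, the function $U+h_*$ solves (1.1).

Let $\mathcal O$ be the set of $(\vartheta,t_*,x_*,\gamma_*)$ for which $U$ exists on $[t_0,t_*]$, stays in the tube, and has $\lambda>\mu/2$. It is relatively open. Define on $\mathcal O$ the continuous map
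$$\Theta=\big(\log(\mu/\lambda(t_*)),\ x_*-x(t_*),\ \gamma_*-\gamma(t_*)\big),$$
where $\gamma$ is lifted continuously to $\mathbb R$. At a zero of $\Theta$ the wave is aimed exactly at the core. We need a priori bounds only at zeros.

**Lemma 6.1.** *For small $\mu$, every zero of $\Theta$ satisfies, on $[t_0,t_*]$,*
$$|b|+\|\varepsilon\|_{H^1}\le\tfrac34\delta,\qquad\lambda\ge\tfrac34\mu,\qquad\lambda\le\tfrac43\lambda(t_0),\qquad s\le C_\mu .$$
*Moreover $W(t_*)=Q+r+W^\flat$, where $\|r\|_{H^1}\le\delta_k$, $\|W^\flat\|_2\lesssim\delta$, and $\|\nabla W^\flat\|_2\to0$ as $\mu\to0$.*

*Proof.* Rescale so that $h_*=h$. The final time is then $-k$. The final parameters are $\lambda=1$, $x=0$, $\gamma=0$, and $\lambda>1/2$ throughout. Put $L_*=\log\log(1/\mu)$. A quantity is *negligible* if it is $O(L_*^{-n})$ for every $n$. All norms of $G$ below are renormalized.

*Step 1: geometry and size of the force.* We have
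$$|F(U+h)-F(U)-F(h)|\lesssim|h|^{4/d}|U|+1_{d\le3}|h||U|^{4/d}.$$
So $\|G\|_2\lesssim\lambda/|t|$ whenever $\lambda\le|t|$. By (3.2), $|(\lambda^2)_t|+|x_t|\lesssim\delta+\lambda/|t|$. A continuity argument backward from $t=-k$ gives
$$\lambda^2\le|t|,\qquad|x(t)|\le|t|,\qquad\|G\|_2\lesssim1/\lambda.\tag{6.1}$$
Hence $G$ is supported in the renormalized annulus $\Sigma$, which lies in $|y|\ge\frac k2|t|^{1/2}$. On $\Sigma$, the functions $Q$ and $Z$ are $O(\delta_k|t|^{-10})$ in $H^1\cap L^\infty$.

The gradient of $F(U+h)-F(U)-F(h)$ is
$$\big(F'(U+h)-F'(U)\big)\nabla U+\big(F'(U+h)-F'(h)\big)\nabla h .$$
Apart from the contribution of $\mathsf e$, (2.2) and Lemma 5.2 therefore give
$$|G|+|\nabla G|\lesssim k\lambda\Big[\frac{\lambda^2}{t^2}+1_{d\le3}\Big(\frac\lambda{|t|}\Big)^{d/2}|W|^{4/d-1}\Big](|W|+|\nabla W|)\,1_\Sigma.\tag{6.2}$$
The factor $k$ comes only from $\nabla h$, whose renormalized supremum is $O(k)$. So, on an $s$-interval of unit length, rescaled to $\lambda\sim1$, the Strichartz estimates give
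$$\|U\|_{V^2}\lesssim1,\qquad\|\nabla U\|_{V^2}\lesssim k.\tag{6.3}$$
By (6.1) and (6.2),
$$\|G\|_{H^1}\lesssim\lambda^2\big(g(t)\|W\|_{H^1(\Sigma)}+\delta_k|t|^{-5/2}\big),\tag{6.4}$$
where
$$g=k|t|^{-5/4}\big(1+1_{d=3}\|W\|_\infty^{1/3}\big)+1_{d=2}\,k|t|^{-1}\|W\|_{L^\infty(\Sigma)} .$$

*Step 2: the early stage.* We claim that for some $\theta_1\in(0,1]$,
$$\int\Omega\,ds\le C_k\lambda^{-\theta_1}\quad\text{on unit $s$-intervals}.$$
For $d\ge3$ this follows from $\Omega\lesssim\|G\|_{H^1}$, (6.1), (6.3) and (6.4).

For $d=2$, every term of $\Omega$ except $(iG,\Delta W)$ is $O(\|G\|_2)=O(1/\lambda)$. In the remaining term split $W$ at frequency $\lambda^{1/2}$. The low part contributes $O(\lambda^{-1/2})$. By (6.2), the high part $W_{hi}$ contributes
$$O\big(k/\lambda+k\|W\nabla W_{hi}\|_2\big).$$
Its integral is at most $C_k\lambda^{-c}$, by Lemma 4.1(b) and (6.3). This proves the claim.

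Let $t_1$ be the first time at which $\lambda=L_*^{8/\theta_1}$, and put $s_1=s(t_1)$. While (H) holds on $[t_0,t_1]$, we have $L\lesssim L_*$, and hence $\int L^6\Omega\,ds\le C_kL_*^{-1}$. So (F) holds, and by continuity Proposition 3.2 applies on all of $[t_0,t_1]$. Since also $|\lambda_s/\lambda|\le1$, we get
$$\log s_1=(1+o(1))L_*,\qquad b(t_1)\ge1/L_*,\qquad\mathfrak e(t_1)\lesssim L_*^{-5}.$$

*Step 3: the core stays close to $Q$.* Choose a good time $s_2\in[s_1/2,s_1]$ and put $M=s_1^{-1/8}/\lambda(s_2)$. Let $W^\flat$ and $W^\sharp$ be the renormalizations of $S_MU$ and $(1-S_M)U$. Put $m=\|W^\sharp-Q\|_{H^1}$.

For $t\ge t_1$, bootstrap
$$s-s_1\le L_*^2,\qquad\lambda(t'')\le2\lambda(t')\ \ (t_1\le t'\le t''),\qquad m\le L_*^{-1/2}+k^{-4}|t|^{-1}.\tag{6.5}$$
Then $M\lambda\lesssim s_1^{-1/8}$. So $W^\flat$ is negligible in $\dot H^1\cap L^p\cap L^\infty$. Combining its $L^2$ and $L^\infty$ bounds gives $\|W^\flat\|_{L^2(\Sigma)}\le s_1^{-c}|t|^{1/8}$.

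At time $s_2$ we have $\|W^\sharp\|_2^2\le\|Q\|_2^2+CL_*^{-2}$. Also
$$\partial_s\|W^\sharp\|_2^2=-2(iF(W),W^\flat)-2(iG,W^\sharp).$$
The first term is $O((M\lambda)^{2/p})$, and its integral from $s_2$ on is negligible. By (6.1) and (H), the integral of the second term over $[s_2,s_1]$ is $O(L_*^{-2})$.

Apply (W) to $W^\sharp$. The parameters in (M3) depend Lipschitz-continuously on the function, and those of $\mathsf gQ$ are $\mathsf g$ and $b=0$. Using also (3.8), started at $s_1$, we obtain
$$m^2+b^2+\mathcal E\lesssim L_*^{-2}+\int_{s_1}^s\Omega_1,\qquad\Omega_1:=\Omega_0+|(iG,W^\sharp)|.\tag{6.6}$$
In particular (6.5) holds strictly at $t_1$.

Since $G$ is supported in $\Sigma$, each pairing in $\Omega_1$ is at most
$$C\|G\|_{H^1}\big(m+\delta_k|t|^{-10}+\|W^\flat\|_{H^1(\Sigma)}\big).$$
Insert (6.4), and use $\delta_k|t|^{-5/2}m\le gm^2+\delta_k^2|t|^{-15/4}$. Up to a negligible error, this gives
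$$\int_{s_1}^s\Omega_1\,ds'\lesssim\int_{t_1}^tgm^2\,dt'+\delta_k^2|t|^{-11/4}.\tag{6.7}$$

We also have
$$\int_{t_1}^tg\,dt'\lesssim k^{4/3}|t|^{-1/4}+o(1)\qquad(\mu\to0).\tag{6.8}$$
For $d\ge4$ this is immediate. For $d=3$ it follows from (6.3), which controls $\|W\|_\infty$ on average over unit $s$-intervals. For $d=2$, use (6.3), (6.5), the inequality
$$\|W^\sharp-Q\|_\infty\lesssim m^{1/2}(1+\|\nabla W\|_4)^{1/2},$$
and $\int_{t_1}^tdt'/|t'|\lesssim\log L_*$. The last bound holds because $t-t_1\le L_*^C$.

Since $|t|\ge k$, Gronwall's inequality in (6.6)–(6.7) loses a factor $\exp(Ck^{13/12})$, which $\delta_k$ absorbs. Thus
$$m+|b|+\mathcal E^{1/2}\le C_kL_*^{-1}+\delta_k|t|^{-11/8}.\tag{6.9}$$
This improves the last bound in (6.5).

*Step 4: the core does not bounce.* First consider $|t|\ge L_*^{3/4}$. By (6.7)–(6.9), $m+|b|\le C_k/L_*$ and $\int\Omega_0\,ds=o(L_*^{-2})$. On this range bootstrap in addition
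$$b\ge\frac1{4L_*},\qquad\lambda(s')\le2\lambda(s)e^{-(s'-s)/(8L_*)} .$$
Then $\Gamma$ is negligible, and (3.8) gives $\int\mathfrak e\,ds=o(1/L_*)$. By (3.4) and (3.5),
$$b\ge\frac1{2L_*},\qquad\lambda(s')\le(1+o(1))\lambda(s)e^{-(s'-s)/(4L_*)} .$$
This closes the additional bootstrap. Since $\lambda>1/2$, this range has $s$-length $O(L_*\log L_*)$.

Next consider $|t|\le L_*^{3/4}$. Since $ds\le4\,dt$, this range has $s$-length at most $4L_*^{3/4}$. By (3.2), (6.7) and (6.9),
$$\int|\lambda_s/\lambda|\,ds\le C_kL_*^{-1/4}+\delta_k .$$

So (6.5) closes. Together with Step 2, we obtain $\lambda(t'')\le\frac43\lambda(t')$ for all $t'\le t''$. This gives both bounds on $\lambda$, and $s$ is bounded in terms of $\mu$. After $t_1$ the mass of $U$ changes by $o(1)+\delta_k$, so (6.9) gives $|b|+\|\varepsilon\|_{H^1}\le\frac34\delta$. The last assertion is (6.9) at $t=-k$, with $r=W^\sharp-Q$. ∎

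### 6.2. Conclusion

By Lemma 6.1 and (3.2), the zeros of $\Theta$ form a bounded set on which $t_*-t_0$ is bounded away from $0$. Consider a limit of zeros. By continuous dependence, its solution obeys the closed bounds of Lemma 6.1 for as long as it exists. So it is bounded in $H^1$ and exists up to $t_*$, and the limit lies in $\mathcal O$. The zero set is therefore compact in $\mathcal O$, and the Brouwer degree of $\Theta(\vartheta,\cdot)$ does not depend on $\vartheta$.

For $\vartheta=0$ we have $U=u$. The slice of $\mathcal O$ is $(t_0,t_\mu)\times\mathbb R^{d+1}$, where $t_\mu$ is the first time at which $\lambda=\mu/2$. The first component of $\Theta$ depends only on $t_*$ and passes from negative to positive values. The other components are translations in $(x_*,\gamma_*)$. So the degree is $1$, and there is a zero with $\vartheta=1$.

For each small $\mu$ we thus obtain an $H^1$ solution $v_\mu=U+h_*$ of (1.1) with $\|v_\mu(t_0)-u(t_0)\|_2\le2a$. In the rescaled variables,
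$$v_\mu(-k)=Q+h(-k)+r_\mu+W_\mu^\flat .$$
Along a sequence $\mu\to0$ we have $r_\mu\rightharpoonup r$ in $H^1$. Let $V$ be the solution with $V(-k)=Q+h(-k)+r$. Since $2\delta_k\le e^{-Ck}$ for large $k$, Lemma 5.1 gives $V\in L^p([-k,\infty))$.

The remainder $r_\mu-r+W_\mu^\flat$ has $L^2$ norm $O(\delta)$ and tends weakly to $0$ in $H^1$. Let $Y_\mu$ be the solution with this data. By small data theory it is global and bounded in $L^p\cap L^\infty H^1$. By compactness and uniqueness, $Y_\mu\to0$ in $L^2_{loc}$ of space-time. Approximating $V$ in $L^p$ by test functions, we get $\|VY_\mu\|_{L^{p/2}}\to0$. Since
$$|F(V+Y)-F(V)-F(Y)|\lesssim|VY|^\nu(|V|+|Y|)^{p-1-2\nu},$$
the function $V+Y_\mu$ solves (1.1) up to an error tending to $0$ in $L^{p'}$. By (S), for small $\mu$ in our sequence, $v_\mu$ is global forward in time and scatters.

Finally, $t_0$ was fixed before $a$. Applying (S) backward on $[0,t_0]$, the solution $v_\mu$ extends to time $0$, with $v_\mu(0)\in H^1$ and
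$$\|v_\mu(0)-u_0\|_2\le C(u,t_0)\,a .$$
Taking $a$ small proves Theorem B. ∎
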